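\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Span}{span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
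\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The optimal Solomon--Tits theorem for rings of finite stable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal connectivity bound for the Tits complex $\cT_n(R)$ in terms of the stable rank of $R$. If the stable rank is at most $s$, where $s\geq2$, then $\cT_n(R)$ is $(\lceil n/s\rceil+\lceil (n-1)/s\rceil-3)$-connected. For each $s$, one commutative domain attains this bound for every $n$. In particular, the Solomon--Tits theorem holds for all rings of stable rank two, and can fail in Krull dimension two. We also determine the rings of $S$-integers in number fields whose Steinberg modules are generated by apartment classes. For this we prove that the partial basis complex is Cohen--Macaulay over every totally imaginary number ring with infinitely many units, the case left open by Church--Farb--Putman.
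\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Scalamandre \cite{Sca} attached to each commutative ring $R$ a Tits complex $\cT_n(R)$, built from flags of free summands of $R^n$. He showed that it is a wedge of $(n-2)$-spheres when $R$ has stable rank one or is a ring of $S$-integers. In this paper, we prove a connectivity theorem for every ring of finite stable rank, and show that it is best possible for every $n$ and every bound on the stable rank. The complex remains spherical in stable rank two. For stable rank $s\geq3$, the optimal range has slope $2/s$, in contrast with the slope $1$ of van der Kallen's theorem on unimodular sequences. We then turn to the other half of the Solomon--Tits theorem, generation by apartments, and settle it for all rings of $S$-integers in number fields.

\subsection{Classical Theory and Earlier Work}

Our rings are associative, unital and nonzero, and our modules are right modules. We assume that free modules have a well-defined rank. This is automatic for commutative rings and for rings of finite stable rank.

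\begin{defn}
For a free $R$-module $M$ of finite rank, let $\bbT(M)$ be the set of submodules $0\neq V\subsetneq M$ with $V$ and $M/V$ free. Write $V\leq W$ if $V\subseteq W$ and $W/V$ is free. The \emph{Tits complex} $\cT_n(R)$ is the nerve of the poset $\bbT(R^n)$, and the \emph{Steinberg module} is
\[\St_n(R)=\tilde{\HH}_{n-2}(\cT_n(R);\bbZ).\]
\end{defn}

For commutative rings, this is the complex of \cite[\S3.3]{Sca}. It has dimension $n-2$. The spans of the proper nonempty subsets of a basis of $R^n$ form an $(n-2)$-sphere in it, whose fundamental class is called an \emph{apartment class}.

A complex is \emph{$d$-spherical} if it has dimension $d$ and is $(d-1)$-connected. It is \emph{Cohen--Macaulay of dimension $d$} if, in addition, the link of each $k$-simplex is $(d-k-1)$-spherical. Over a field, $\cT_n$ is the Tits building, and the Solomon--Tits theorem \cite{Solomon} says that it is Cohen--Macaulay and that apartment classes generate $\St_n$.

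Scalamandre \cite[Theorem A]{Sca} proves that $\cT_n(R)$ is Cohen--Macaulay for commutative rings satisfying Bass' condition $SR_2$ (see \S\ref{sec:SR}), and for \emph{Dedekind domains of arithmetic type}. By the latter we mean rings $\cO_S$ of $S$-integers in a number field, where $S$ is a finite set of places containing the infinite ones. Bernard--Miller--Sroka \cite{BeMS} obtain the same conclusion for possibly noncommutative rings over which stably free modules are free and all the \emph{partial basis complexes} $\cB_n(R)$ are Cohen--Macaulay. Here the simplices of $\cB_n(R)$ are the nonempty subsets of bases of $R^n$. Xu \cite[Theorem 3.1]{Xu} records the statement for quotients and localizations of Dedekind domains, attributing it to \cite{Sca}.

\subsection{The Tits Complex and the Stable Range}

For $s\geq2$ and $n\geq0$, set
\[\kappa_s(n)=\Big\lceil\frac ns\Big\rceil+\Big\lceil\frac{n-1}s\Big\rceil.\]
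Thus $\kappa_2(n)=n$. Our first main theorem is the following.

\begin{mainthm}\label{thm:conn}
Let $s\geq2$, and let $R$ be a ring satisfying $SR_{s+1}$. Then $\cT_n(R)$ is $(\kappa_s(n)-3)$-connected for all $n\geq1$. If $R$ satisfies $SR_3$, then $\cT_n(R)$ is Cohen--Macaulay of dimension $n-2$.
\end{mainthm}

Both of Scalamandre's families satisfy $SR_3$. So does every commutative Noetherian ring of dimension one, such as a Dedekind domain or a nonmaximal order. Further examples are $\bbZ[G]$ for a finite group $G$, and $\bbF_q[x,y]$ \cite[\S17]{VS}. Theorem \ref{thm:conn} needs no hypothesis on $K_1$ or $K_2$, and it does not require $\cB_n(R)$ to be Cohen--Macaulay.

One might hope that $\cT_n(R)$ is spherical for all commutative rings. Failing that, one might expect it to be $(n-s-1)$-connected under $SR_{s+1}$, as $\cB_n(R)$ is. Both statements are false, and Theorem \ref{thm:conn} cannot be improved for any pair $(s,n)$.

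\begin{mainthm}\label{thm:sharp}
For each $s\geq2$ there is a commutative domain $R_s$, finitely generated over $\bbR$ and of Krull dimension $s-1$, hence satisfying $SR_{s+1}$, such that for all $n\geq2$
\[\tilde{\HH}_i(\cT_n(R_s);\bbQ)\neq0\quad\Longleftrightarrow\quad\kappa_s(n)-2\leq i\leq n-2.\]
\end{mainthm}

For example, over the two-dimensional domain $R_3$, the Tits complex is not spherical for any $n\geq3$. These theorems extract everything that the stable rank says about the connectivity, but an individual ring may do better. We leave open the following case.

\begin{quest}
Is $\cT_n(\bbZ[x])$ Cohen--Macaulay for all $n$?
\end{quest}

\subsection{Apartments and the Cohomology of Arithmetic Groups}

For a Euclidean domain, Ash--Rudolph \cite{AR} showed that apartment classes generate $\St_n$, and Maazen \cite{Maazen} showed that $\cB_n$ is Cohen--Macaulay. Church--Farb--Putman \cite[Theorem E]{CFP} proved that $\cB_n(\cO_S)$ is Cohen--Macaulay if $\abs S\geq2$ and $S$ contains a non-complex place. Generation by apartments follows for these rings (\cite[Theorem A]{CFP} for PIDs, \cite[Theorem B]{Sca} in general). In the other direction, $\cB_n$ is not Cohen--Macaulay over a non-Euclidean imaginary quadratic number ring \cite[Theorem 2.1]{CFP}, and Miller--Patzt--Wilson--Yasaki \cite{MPWY} showed that generation fails for the PIDs among these rings.

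This leaves the rings of integers of totally imaginary fields of degree at least $4$. We treat all of them, which completes the classification.

\begin{mainthm}\label{thm:apts}
Let $\cO$ be a Dedekind domain of arithmetic type, and let $n\geq2$. The following are equivalent:
\begin{enumerate}
\item $\cB_n(\cO)$ is Cohen--Macaulay of dimension $n-1$.
\item $\St_n(\cO)$ is generated by apartment classes.
\item $\SL_2(\cO)$ is generated by elementary matrices.
\item $\cO$ is not a non-Euclidean ring of integers of an imaginary quadratic field.
\end{enumerate}
\end{mainthm}

Combining this with \cite{CFP} and \cite{BeMS} gives two applications.

\begin{mainthm}\label{thm:appl}
Let $K$ be a number field which is not imaginary quadratic, and let $n\geq2$.
\begin{enumerate}
\item Let $\nu$ be the virtual cohomological dimension of $\SL_n(\cO_K)$. Then the group $\HH^\nu(\SL_n(\cO_K);\bbQ)$ vanishes if and only if $K$ has class number one.
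\item The map
\[\HH_i(\GL_{n-1}(\cO_K);\bbZ[\tfrac12])\to\HH_i(\GL_n(\cO_K);\bbZ[\tfrac12])\]
is surjective for $i\leq n-1$ and an isomorphism for $i\leq n-2$.
\end{enumerate}
\end{mainthm}

\begin{rem}
Theorem \ref{thm:appl} was known when $K$ has a real embedding or $\cO_K$ is Euclidean. Under the Generalized Riemann Hypothesis, a number ring of class number one with infinitely many units is Euclidean \cite{Weinberger}; see \cite{Grobner} for recent unconditional progress on this problem. So for PIDs, Theorems \ref{thm:apts} and \ref{thm:appl} were known conditionally, and our proof makes them unconditional. The Euclidean route is unavailable when the class number exceeds one.
\end{rem}

Theorems \ref{thm:conn} and \ref{thm:sharp} are proved in \S4, using only \S2.1 and \S3. The totally imaginary case occupies \S5, and Theorems \ref{thm:apts} and \ref{thm:appl} are deduced in \S6.

\section{Algebraic Preliminaries}

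This section contains the ring theory and number theory that we need. The only new result in it is Proposition \ref{prop:pairs}.

\subsection{Stable Range Conditions}\label{sec:SR}

A vector in $R^k$ is \emph{unimodular} if some linear form takes the value $1$ on it.

\begin{defn}
Let $k\geq2$. A ring $R$ satisfies $SR_k$ if, for each unimodular vector $(r_1,\dots,r_k)$, there are $t_i\in R$ making $(r_1+t_1r_k,\dots,r_{k-1}+t_{k-1}r_k)$ unimodular. The \emph{stable rank} of $R$ is the least $s$ for which $SR_{s+1}$ holds.
\end{defn}

We use the following standard facts; see \cite[\S V.3]{Bass}.
\begin{itemize}
\item Semilocal rings satisfy $SR_2$.
\item A module-finite algebra over a commutative Noetherian ring of Krull dimension $d$ satisfies $SR_{d+2}$.
\item If $R$ satisfies $SR_{s+1}$ and $k\geq s+1$, then $R$ satisfies $SR_k$, and the group generated by elementary matrices is transitive on the unimodular vectors of $R^k$.
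\end{itemize}

\subsection{Dedekind Domains}

\begin{lem}\label{lem:ded}
Let $\cO$ be a Dedekind domain.
\begin{enumerate}
\item Let $\fa,\fb$ be ideals with $\fb\neq0$, and suppose that $a\cO+\fa=\cO$. Then some element of $a+\fa$ is invertible modulo $\fb$.
\item Let $F$ be free of rank $k\geq2$, let $N$ be an ideal, and let $\lambda\colon F\to\cO/N$ be a linear surjection. Then $F$ has a basis on which $\lambda$ takes the values $0,\dots,0,1$.
\end{enumerate}
\end{lem}

\begin{proof}
Quotients of $\cO$ by nonzero ideals are Artinian, so they satisfy $SR_2$. This gives (1). If $N\neq0$, it also shows that the row of values of $\lambda$ on a basis can be carried to $(0,\dots,0,1)$ by elementary operations, and these lift to $\cO$. If $N=0$, then $\ker\lambda$ is stably free, hence free by Steinitz' theorem, and (2) follows.
\end{proof}

\subsection{Congruence Subgroups of $\SL_2$}\label{sec:SL2}

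In this subsection, $K$ is a totally imaginary number field of degree at least $4$, so that its ring of integers $\cO$ has infinitely many units. Let $m$ be the number of roots of unity in $K$. For a nonzero ideal $\fa$, let $r(\fa)$ be the divisor of $m$ such that, for each prime $p\mid m$, the exponent $\ord_p r(\fa)$ is the integer in $[0,\ord_pm]$ nearest to
\begin{equation}\label{eq:r}
\min_{\fp\mid p}\left\lfloor\frac{\ord_\fp\fa}{\ord_\fp p}-\frac1{p-1}\right\rfloor .
\end{equation}
Write $e_{ij}(t)$ for the elementary matrices, and define
\[G(\fa)=\left\{\begin{bmatrix}a&b\\ *&d\end{bmatrix}\in\SL_2(\cO)\ \middle|\ a-1,\,b,\,d-1\in\fa\right\},\qquad E(\fa)=\langle e_{12}(\fa),e_{21}(\cO)\rangle.\]

\begin{thm}[Bass--Milnor--Serre, Vaserstein, Liehl]\label{thm:VL}
The subgroup $E(\fa)$ is normal of index $r=r(\fa)$ in $G(\fa)$. If $(a,b)$ is the first row of an element of $E(\fa)$, then the power residue symbol $\left(\frac ba\right)_r$ equals $1$.
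\end{thm}

Indeed, $G(\fa)/E(\fa)\cong SK_1(\cO,\fa)$ by Vaserstein \cite{Vaserstein}, whose proof was completed by Liehl \cite{Liehl}. Bass--Milnor--Serre \cite[Theorems 3.6 and 4.1]{BaMS} show that this group has order $r$, and that $\left(\frac ba\right)_r$ is a Mennicke symbol. In particular, the symbol is unchanged by $b\mapsto b+ta$ for $t\in\fa$, and by $a\mapsto a+tb$ for $t\in\cO$.

The nontriviality of these groups is what excludes totally imaginary fields from \cite{CFP}. We will work with a class of ideals for which the obstruction can be removed.

\begin{defn}
An ideal $I\subseteq\cO$ is \emph{tame} if $I\not\subseteq\fp^2$ for every prime $\fp$ dividing $m$.
\end{defn}

Since $m$ is even, tame ideals are nonzero. Any ideal containing a tame ideal is tame.

\begin{prop}\label{prop:pairs}
Let $I$ be tame, and let $y,y'\in1+I$ generate the unit ideal. Then $(y,y')$ can be carried to $(1,1)$ by a sequence of moves
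\[(y,y')\mapsto(y+ty',\,y')\quad\text{or}\quad(y,y')\mapsto(y,\,y'+ty),\qquad t\in I.\]
\end{prop}

\begin{proof}
The moves are reversible and preserve the hypotheses. As $I$ is tame, we can choose $c\in I$ with $\ord_\fp c=1$ for all $\fp\mid m$.

We first arrange that $y\equiv y'\equiv1\pmod{c^2}$. We have $y\cO+y'I=\cO$, so by Lemma \ref{lem:ded}(1) one move makes $y$ invertible modulo $c^2$. Let $z$ be an inverse. Adding $(1-y')zy$ to $y'$ makes $y'\equiv1$. After that, adding $(1-y)y'$ to $y$ makes $y\equiv1$.

Now choose $b\in c^2\cO$ and $d\in\cO$ with $yd-y'b=1$. The matrix
\[g=\begin{bmatrix}y-b&b\\y'-d&d\end{bmatrix}\in\SL_2(\cO)\]
is congruent to the identity modulo $c^2$, and sends the column $(1,1)$ to $(y,y')$.

For $0\neq x\in\cO$, let $\delta_x$ be the diagonal matrix with entries $x,1$, and put
\[G[x]=\delta_x^{-1}G(x^2\cO)\delta_x,\qquad E[x]=\delta_x^{-1}E(x^2\cO)\delta_x=\langle e_{12}(x\cO),e_{21}(x\cO)\rangle.\]
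The group $G[c]$ contains every element of $\SL_2(\cO)$ congruent to the identity modulo $c^2$, so it contains $g$. The generators of $E[c]$ act on columns by moves. It is therefore enough to find an element of $E[c]$ sending $(1,1)$ to $(y,y')$.

The index of $E[c]$ in $G[c]$ is $r(c^2\cO)$, which we compute from \eqref{eq:r}. If $p\mid m$ is odd, then $K$ contains the $p$th roots of unity, so $\ord_\fp p\geq p-1$ for each $\fp\mid p$. The quantity inside the floor is then at most $1/(p-1)<1$. For $p=2$ it is $2/\ord_\fp(2)-1$. Hence the index is $2$ if the prime $2$ is unramified in $K$, and is $1$ otherwise. In the second case $g\in E[c]$, and we are done.

Suppose that $2$ is unramified. Then $c/2$ is an element of $\cO$ prime to $2$, and the trace $\cO/2\cO\to\bbF_2$ is surjective. So there is a multiple $\rho$ of $(c/2)^2$ with odd trace. Set $t=4\rho\in c^2\cO$ and
\[h=\begin{bmatrix}1+t&-t\\t&1-t\end{bmatrix}\in G[c].\]
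This matrix fixes $(1,1)$. We claim that $h\notin E[c]$. Since $E[c]\subseteq E[2]$, it suffices to show that $\delta_2h\delta_2^{-1}\notin E(4\cO)$. We have $r(4\cO)=2$, and the first row of $\delta_2h\delta_2^{-1}$ is $(1+t,-2t)$. Its quadratic residue symbol is
\[\left(\frac{-2t}{1+t}\right)_2=\left(\frac2{1+t}\right)_2=\left(\frac2{\Nm(1+t)}\right),\]
where the last term is the Jacobi symbol of the norm, a positive odd integer. The second equality holds because, for an odd prime $\ell$, the quadratic character of $2$ in $\bbF_{\ell^f}$ is $\left(\frac2\ell\right)^f$. Finally,
\[\Nm(1+4\rho)\equiv1+4\Tr(\rho)\equiv5\pmod8.\]
So the symbol is $-1$, and the claim follows from Theorem \ref{thm:VL}. As $E[c]$ has index $2$, it contains $g$ or $gh$, and both send $(1,1)$ to $(y,y')$.
\end{proof}

\section{Simplicial Complexes}

We recall some tools for proving connectivity, and then establish the properties of $\cB_n(R)$ and $\cT_n(R)$ on which the main theorems rest.

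\subsection{Topological Tools}

We do not distinguish a poset from its nerve. Every space is $(-2)$-connected, and $(-1)$-connected means nonempty. The empty complex is $S^{-1}$. The join of an $a$-connected and a $b$-connected complex is $(a+b+2)$-connected. A map is \emph{$c$-connected} if it is bijective on $\pi_i$ for $i<c$ and surjective on $\pi_c$.

For a poset map $f\colon X\to Y$, write $f/y=\{x\in X\mid f(x)\leq y\}$. The next lemma is a well-known variant of Quillen's fiber theorems \cite{Quillen}; compare \cite{BWW}.

\begin{lem}\label{lem:fiber}
Let $f\colon X\to Y$ be a poset map, with $Y$ finite-dimensional. If $(f/y)*Y_{>y}$ is $(c-1)$-connected for every $y\in Y$, then $f$ is $c$-connected.
\end{lem}

\begin{proof}
Extend the orders on $X$ and $Y$ to $M=X\sqcup Y$ by declaring $x<y$ when $f(x)\leq y$. Then $M$ deformation retracts to $Y$ by a map restricting to $f$ on $X$. Build $M$ from $X$ by adding the elements of $Y$ in order of decreasing height. Elements of the same height are incomparable, and adding $y$ attaches a cone on $(f/y)*Y_{>y}$. Hence $(M,X)$ is $c$-connected.
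\end{proof}

We also use the standard ``bad simplex'' argument. We write $\abs\sigma$ for the number of vertices of a simplex $\sigma$.

\begin{lem}\label{lem:bad}
Let $X_0$ be a full subcomplex of a finite-dimensional complex $X$. Call a nonempty simplex $\sigma$ \emph{bad} if none of its vertices lie in $X_0$, and set $G_\sigma=X_0\cap\lk\sigma$. If $G_\sigma$ is $(n-\abs\sigma-2)$-connected for all bad $\sigma$, then $(X,X_0)$ is $(n-2)$-connected.
\end{lem}

\begin{proof}
Let $X_p$ consist of the simplices with at most $p$ vertices outside $X_0$. We obtain $X_p$ from $X_{p-1}$ by attaching, for each bad $\sigma$ with $\abs\sigma=p$, the contractible complex $\sigma*G_\sigma$ along $\partial\sigma*G_\sigma$. The latter is $(n-3)$-connected.
\end{proof}

A \emph{complete join} over a complex $Z$ is obtained by replacing each vertex of $Z$ with a nonempty set of lifts. Its simplices are formed by taking a simplex of $Z$ and choosing one lift of each vertex, in all possible ways.

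\begin{prop}[Hatcher--Wahl, {\cite[Proposition 3.5]{HW}}]\label{prop:join}
A complete join over a Cohen--Macaulay complex of dimension $d$ is Cohen--Macaulay of dimension $d$.
\end{prop}

\subsection{The Partial Basis Complex}

Let $\cU_n(R)\supseteq\cB_n(R)$ be the complex whose simplices are the bases of nonzero free summands of $R^n$, with no condition on the complement.

\begin{thm}[van der Kallen, {\cite[Theorem 2.6]{vdK}}]\label{thm:vdK}
If $R$ satisfies $SR_{s+1}$, then $\cU_n(R)$ is $(n-s-1)$-connected.
\end{thm}

Van der Kallen works with the poset of ordered sequences. A total order on the vectors exhibits the poset of simplices of $\cU_n(R)$ as a retract of that poset, which gives the form above. The following consequence is stated in \cite{CFP} and \cite{Sca}. We include a proof, because $\cU_n(R)$ and $\cB_n(R)$ can differ in dimension $n-s$, where the last null-homotopies lie.

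\begin{prop}\label{prop:B}
If $R$ satisfies $SR_{s+1}$ and $n\geq1$, then $\cB_n(R)$ is nonempty and $(n-s-1)$-connected.
\end{prop}

\begin{proof}
We may assume that $p=n-s\geq1$. Unimodular vectors in free modules of rank at least $s+1$ belong to bases. Applying this one vector at a time shows that every simplex of $\cU_n(R)$ with at most $p$ vertices is a partial basis. So the two complexes have the same $(p-1)$-skeleton.

Let $\sigma=\{v_0,\dots,v_p\}$ be a $p$-simplex of $\cU_n(R)$. There is a linear map $R^n\to R^p$ with $v_i\mapsto e_i$ for $i\geq1$ and $v_0\mapsto e_1+\dots+e_p$. It restricts to an isomorphism on the span of each facet of $\sigma$, so its kernel $C$ is a complement to all of these spans. The facets are partial bases, so $C\cong R^s$. Any member of a basis of $C$ therefore cones off $\partial\sigma$ inside $\cB_n(R)$.

It follows that the inclusion of the common $(p-1)$-skeleton into $\cB_n(R)$ extends over the $p$-skeleton of $\cU_n(R)$. That skeleton is $(p-1)$-connected by Theorem \ref{thm:vdK}, and hence so is $\cB_n(R)$.
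\end{proof}

\subsection{The Tits Complex}

If $V\in\bbT(M)$, the definition of the order gives
\begin{equation}\label{eq:links}
\bbT(M)_{<V}=\bbT(V),\qquad\bbT(M)_{>V}\cong\bbT(M/V).
\end{equation}
So the link of a vertex of rank $a$ in $\cT_{a+b}(R)$ is $\cT_a(R)*\cT_b(R)$.

Let $\cB'_n(R)$ be the $(n-2)$-skeleton of $\cB_n(R)$. As in \cite{CFP} and \cite{Sca}, we compare it with the Tits complex using the poset map
\[\Span\colon\sd\cB'_n(R)\to\cT_n(R),\]
where $\sd$ denotes the poset of simplices. If $V$ has rank $j$, then $\Span/V$ is the poset of partial bases of $V$. Therefore
\begin{equation}\label{eq:fiber}
(\Span/V)*\bbT(R^n)_{>V}\cong\cB_j(R)*\cT_{n-j}(R).
\end{equation}

Our negative results come from the next proposition. It is a space-level form, valid over any ring, of the familiar product on Steinberg modules (see \cite{MNP}). The homotopy type of the poset $P$ in its proof is a case of \cite[Theorem 5.1]{Walker}. For a related use of products to propagate nonvanishing, see \cite{BMP}.

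\begin{prop}\label{prop:retract}
Let $a,b\geq1$, and let $V$ be a vertex of rank $a$ in $\cT_{a+b}(R)$. Collapsing the full subcomplex on the other vertices gives a map
\[q_V\colon\cT_{a+b}(R)\to\Sigma\lk V\cong\Sigma\big(\cT_a(R)*\cT_b(R)\big).\]
This map has a right homotopy inverse.
\end{prop}

\begin{proof}
Write $R^{a+b}=V\oplus W$. Let $\widehat\bbT(V)=\bbT(V)\cup\{0,V\}$, and similarly for $W$. Give
\[P=\big(\widehat\bbT(V)\times\widehat\bbT(W)\big)\setminus\{(0,0),(V,W)\}\]
the product order. Direct sum is a poset map $\mu\colon P\to\bbT(R^{a+b})$. The only element sent to $V$ is $(V,0)$, and by \eqref{eq:links} the link of $(V,0)$ maps isomorphically onto $\lk V$. Thus $q_V\mu$ is the map which collapses $P'=P\setminus\{(V,0)\}$, and it suffices to show that $P'$ is contractible.

Let $P''\subseteq P'$ consist of the pairs $(A,B)$ with $B\neq0$. For $A_0\in\widehat\bbT(V)$ with $A_0\neq V$, the poset $\{(A,B)\in P''\mid A\geq A_0\}$ is contracted by
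\[(A,B)\geq(A_0,B)\leq(A_0,W).\]
Taking $A_0=0$ shows that $P''$ is contractible. Taking $A_0\neq0$ shows that $\{z\in P''\mid z\geq x\}$ is contractible for each $x\in P'\setminus P''$. For $x\in P''$ this set has a least element. By Quillen's fiber theorem \cite[Proposition 1.6]{Quillen}, the inclusion $P''\to P'$ is a homotopy equivalence.
\end{proof}

\section{Connectivity of the Tits Complex}

In this section we prove Theorems \ref{thm:conn} and \ref{thm:sharp}. Fix $s\geq2$ and write $\kappa=\kappa_s$. Directly from the definition,
\begin{equation}\label{eq:kappa}
\kappa(qs+r)=2q+\min(r,2)\qquad\text{for }q\geq0,\ 0\leq r<s.
\end{equation}
In particular $\kappa(0)=0$ and $\kappa(n+s)=\kappa(n)+2$, and each difference $\kappa(n+1)-\kappa(n)$ is $0$ or $1$.

\subsection{Proof of Theorem \ref{thm:conn}}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Put $\beta(j)=\max(2,\,j-s+2)$. Proposition \ref{prop:B} says that $\cB_j(R)$ is $(\beta(j)-3)$-connected for $j\geq1$. The nondecreasing function $\kappa$ grows by $2$ over any $s$ consecutive steps, and by at most $1$ at each further step. Hence
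\begin{equation}\label{eq:ineq}
\kappa(n)\leq\beta(j)+\kappa(n-j)\qquad\text{for }1\leq j\leq n.
\end{equation}

We induct on $n$. For $n=1$ the assertion is vacuous, since $\kappa(1)-3=-2$. Let $n\geq2$ and $1\leq j\leq n-1$. By induction, $\cB_j(R)*\cT_{n-j}(R)$ has connectivity at least
\[(\beta(j)-3)+(\kappa(n-j)-3)+2\geq\kappa(n)-4.\]
By \eqref{eq:fiber} and Lemma \ref{lem:fiber}, the map $\Span$ is $(\kappa(n)-3)$-connected. Its source is the $(n-2)$-skeleton of $\cB_n(R)$, so it is $(\min(\beta(n),n)-3)$-connected. We have $\kappa(n)\leq n$, and $\kappa(n)\leq\beta(n)$ by \eqref{eq:ineq}. Thus the source is $(\kappa(n)-3)$-connected, and therefore so is $\cT_n(R)$.

For $s=2$, we have shown that every $\cT_n(R)$ is $(n-2)$-spherical. By \eqref{eq:links}, the link of a $k$-simplex is a join $\cT_{n_1}(R)*\dots*\cT_{n_{k+2}}(R)$ with $\sum n_i=n$. This join is $(n-k-3)$-spherical, so $\cT_n(R)$ is Cohen--Macaulay.
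\end{proof}

\subsection{Disconnected Tits Complexes}

We construct a domain of dimension $s-1$ over which $\cT_2,\dots,\cT_s$ are all disconnected. The construction uses the classical map $\bbR P^{j-1}\to\mathrm O(j)$ that sends a line to its reflection.

Let $X_j$ be the space of sequences $(\ell_1,\dots,\ell_j)$ of lines $\ell_i\subseteq\bbR^i$ with
\[\ell_1=\bbR e_1,\qquad\ell_i\subseteq\ell_{i-1}\oplus\bbR e_i\quad\text{for }i\geq2.\]
This is an iterated $\bbR P^1$-bundle (a real Bott tower), so it is a closed connected smooth manifold of dimension $j-1$. Given angles $\theta_2,\dots,\theta_j$, define unit vectors
\[u_1=e_1,\qquad u_i=(\cos\theta_i)\,u_{i-1}+(\sin\theta_i)\,e_i.\]
The map $\theta\mapsto(\bbR u_1,\dots,\bbR u_j)$ is a surjective local diffeomorphism $\bbR^{j-1}\to X_j$. For $j\leq s$, we embed $X_j$ in $X_s$ by repeating the last line.

\begin{defn}
Let $p_i$ be the $i\times i$ matrix of the orthogonal projection onto $\ell_i$, viewed as a function on $X_s$. Let $R_s$ be the $\bbR$-algebra of functions on $X_s$ generated by the entries of $p_2,\dots,p_s$.
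\end{defn}

Since $p_i=u_iu_i^{\mathsf T}$, we have
\[\bbR[\sin^2\theta_2,\dots,\sin^2\theta_s]\subseteq R_s\subseteq\bbR[\cos\theta_2,\sin\theta_2,\dots,\cos\theta_s,\sin\theta_s].\]
The ring on the right consists of analytic functions on $\bbR^{s-1}$, so it is a domain. It is integral over the ring on the left, which is a polynomial ring in $s-1$ variables. Hence $R_s$ is a finitely generated domain of Krull dimension $s-1$, and it satisfies $SR_{s+1}$.

\begin{prop}\label{prop:disc}
The complex $\cT_j(R_s)$ is disconnected for $2\leq j\leq s$.
\end{prop}

\begin{proof}
A basis of $R_s^j$ evaluates to a basis of $\bbR^j$ at each point of $X_j$. So each member $v$ of a basis defines a map $X_j\to\bbR^j\setminus\{0\}$, whose homotopy class we denote by $[v]$. Two members of the same basis have the same class, because the straight-line homotopy between them avoids $0$.

Let $V$ be a vertex of $\cT_j(R_s)$, and let $v$ belong to a basis of $V$. Then $[v]=[z]$ whenever $z$ belongs to a basis of a complement of $V$. Hence $[v]$ depends only on $V$. If $V\leq W$, a basis of $V$ extends to a basis of $W$, so $V$ and $W$ determine the same class. The class is therefore constant on components of $\cT_j(R_s)$. For the vertex $e_1R_s$, it is the class of a constant map.

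The reflection $\id-2p_j$ is its own inverse, so it lies in $\GL_j(R_s)$. Its first column $v$ gives a smooth map $X_j\to S^{j-1}$. We have $v=-e_1$ exactly when $\ell_j=\bbR e_1$. By the definition of $X_j$, this forces $\ell_i=\bbR e_1$ for all $i$. So $-e_1$ has a single preimage, the point $\theta=0$. Near this point,
\[u_j=e_1+\sum_{i=2}^j\theta_ie_i+O(\abs\theta^2),\qquad v=-e_1-2\sum_{i=2}^j\theta_ie_i+O(\abs\theta^2).\]
Thus $-e_1$ is a regular value, and $v$ has degree $1$ modulo $2$. It is not null-homotopic, so $vR_s$ and $e_1R_s$ lie in different components.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The homology vanishes outside the stated range, by Theorem \ref{thm:conn} and because $\cT_n(R_s)$ has dimension $n-2$. For the converse, let
\[\Lambda=\{(n,d)\mid n\geq1,\ \tilde{\HH}_{d-2}(\cT_n(R_s);\bbQ)\neq0\}\cup\{(0,0)\}.\]
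By the K\"unneth formula, $\tilde{\HH}_{d+e-2}(\Sigma(X*Y);\bbQ)$ contains $\tilde{\HH}_{d-2}(X;\bbQ)\otimes\tilde{\HH}_{e-2}(Y;\bbQ)$. So Proposition \ref{prop:retract} shows that $\Lambda$ is closed under addition.

We have $(1,1)\in\Lambda$ because $\cT_1$ is empty, and $(j,2)\in\Lambda$ for $2\leq j\leq s$ by Proposition \ref{prop:disc}. By \eqref{eq:kappa}, it follows that $(n,\kappa(n))\in\Lambda$ for all $n\geq0$. Adding copies of $(1,1)$ gives
\[(n,\ \kappa(n-t)+t)\in\Lambda\qquad\text{for }0\leq t\leq n.\]
As $t$ runs from $0$ to $n$, the second entry goes from $\kappa(n)$ to $n$ in steps of $0$ or $1$. It therefore takes every value in between.
\end{proof}

\section{Connectivity of the Partial Basis Complex}

Throughout this section, $\cO$ is the ring of integers of a totally imaginary field of degree at least $4$, and we use the notation of \S\ref{sec:SL2}. Our goal is to prove that $\cB_n(\cO)$ is Cohen--Macaulay. The induction requires a more general statement.

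Call the last coordinate $L(v)$ of $v\in\cO^n$ its \emph{level}. For a partial basis $\sigma$, let $N_\sigma$ be the ideal generated by the levels of its members. If $\sigma$ is a basis, then $N_\sigma=\cO$.

\begin{defn}
For a subset $A\subseteq\cO$, let $\cB_n[A]$ be the subcomplex of $\cB_n(\cO)$ generated by the bases whose levels all lie in $A$. We call $A$ \emph{admissible} if $A=J\cup(1+I)$ for some ideals $J\subseteq I$ with $I$ tame.
\end{defn}

The ideal $J$ may be zero, and need not be tame. The set $\cO$ is admissible, and $\cB_n[\cO]=\cB_n(\cO)$. If $A$ is admissible, then so is $A+N=(J+N)\cup(1+I+N)$ for every ideal $N$.

\begin{thm}\label{thm:CM}
If $A$ is admissible, then $\cB_n[A]$ is Cohen--Macaulay of dimension $n-1$ for all $n\geq1$.
\end{thm}

Our argument builds on that of Church--Farb--Putman \cite[\S2]{CFP}, who use the sets $I\cup(1+I)$ for all ideals $I$. Lemmas \ref{lem:growH}, \ref{lem:start} and \ref{lem:growA} adapt the three steps of their induction. They pass directly from the levels $\{0,1\}$ to all permitted levels, so arbitrary ideals appear in the links, and over our rings their base case fails for some of these. We instead make an intermediate stop at a set whose nonzero elements are prime to $m$. Only admissible sets then appear in the links, and Proposition \ref{prop:pairs} supplies the base case.

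\subsection{Completions and Links}

For an ideal $H$, set $A_H=\{0\}\cup(1+H)$. In particular, $A_0=\{0,1\}$.

\begin{defn}
If $A\supseteq A_H$, let $\cB_n[A;H]$ be the subcomplex of $\cB_n[A]$ generated by those of its bases which have at least one level in $1+H$.
\end{defn}

If $A=J\cup(1+I)$ with $J\subseteq I$, then
\begin{equation}\label{eq:auto}
\cB_n[A;I]=\cB_n[A].
\end{equation}
This is clear if $I=\cO$. Otherwise it holds because the levels of a basis cannot all lie in the proper ideal $J$.

\begin{lem}\label{lem:complete}
Let $A\supseteq A_H$, and let $\sigma$ be a partial basis with levels in $A$.
\begin{enumerate}
\item Suppose that $\sigma$ lies in a basis of $\cO^n$ which has some level in $1+H$. Then $\sigma$ can be completed to a basis by adding only vectors with levels in $1+H$, and $\sigma\in\cB_n[A;H]$.
\item If $\abs\sigma\leq n-2$, or if $\abs\sigma=n-1$ and $N_\sigma=\cO$, then $\sigma\in\cB_n[A;0]$.
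\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $w$ be a member of the given basis with $L(w)\in1+H$. Replace each member $x$ outside $\sigma\cup\{w\}$ by $x+(1-L(x))w$, whose level is in $1+H$.

For (2), note that $L$ induces a surjection $\cO^n/\Span\sigma\to\cO/N_\sigma$. Some member of a basis of the source maps to $1$. This follows from Lemma \ref{lem:ded}(2) in the first case, and is trivial in the second. That member has a lift of level exactly $1$, so we can apply (1) with $H=0$.
\end{proof}

For a partial basis $\sigma$ and any $A\subseteq\cO$, let $Y_\sigma[A]$ be the complex whose maximal simplices are the sets of $n-\abs\sigma$ vectors with levels in $A$ that complete $\sigma$ to a basis.

\begin{lem}\label{lem:Y}
If $k=n-\abs\sigma\geq2$, then $Y_\sigma[A]$ is a complete join over $\cB_k[A+N_\sigma]$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:ded}(2), there is a surjection $\pi\colon\cO^n\to\cO^k$ with kernel $\Span\sigma$ which preserves levels modulo $N_\sigma$. The levels of the vectors in $\pi^{-1}(x)$ fill out the coset $L(x)+N_\sigma$. So $x$ has a lift with level in $A$ if and only if $L(x)\in A+N_\sigma$. Moreover, $k$ vectors complete $\sigma$ to a basis if and only if their images form a basis of $\cO^k$.
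\end{proof}

\subsection{The Rank Two Case}

\begin{lem}\label{lem:rank2}
If $I$ is tame and $A\supseteq A_I$, then the graph $\cB_2[A;I]$ is connected.
\end{lem}

\begin{proof}
Every vertex is equal or adjacent to a vertex $v$ with level in $1+I$. By Lemma \ref{lem:complete}(1), $v$ lies on an edge $\{v,w\}$ with both levels in $1+I$. These levels generate the unit ideal. For $t\in I$, the sets $\{v+tw,w\}$ and $\{v,w+tv\}$ are edges of the same kind, and each shares a vertex with $\{v,w\}$. By Proposition \ref{prop:pairs}, $v$ is therefore joined by a path to a vertex of level $1$. Every vertex of level $1$ is adjacent to $e_1$.
\end{proof}

This lets us enlarge the ideal in every rank.

\begin{lem}\label{lem:growH}
Let $n\geq3$, let $H\subseteq I$ be ideals with $I$ tame, and let $A\supseteq A_I$. If $\cB_n[A;H]$ is $(n-2)$-connected, then so is $\cB_n[A;I]$.
\end{lem}

\begin{proof}
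Write $X=\cB_n[A;I]$ and $D=\cB_n[A;0]$, so that $D\subseteq\cB_n[A;H]\subseteq X$. By Lemma \ref{lem:complete}(2), $D$ contains the $(n-3)$-skeleton of $X$, and also each $(n-2)$-simplex $\rho$ of $X$ with $N_\rho=\cO$.

Call an $(n-2)$-simplex of $X$ \emph{compressible} if it is homotopic in $X$, relative to its boundary, to a map into $D$. We will show that every $(n-2)$-simplex is compressible. Then every sphere of dimension at most $n-2$ in $X$ can be homotoped into $\cB_n[A;H]$, and the lemma follows. Observe that if all but one of the facets of an $(n-1)$-simplex of $X$ are compressible, then so is the remaining one.

Let $\rho$ be an $(n-2)$-simplex of $X$. By Lemma \ref{lem:complete}(1), it is completed to a basis by a vector $w$ with $L(w)\in1+I$.

Suppose first that at least two members of $\rho$ have nonzero level. The element $L(w)$ is coprime to both $I$ and $N_\rho$. By Lemma \ref{lem:ded}(1), there is $x\in IN_\rho$ such that $L(w)+x$ is coprime to the product of the nonzero levels of $\rho$. Add to $w$ a vector of level $x$ in $\Span\rho$. The level of $w$ remains in $1+I$, so $\rho\cup\{w\}$ is still a simplex of $X$. Each of its facets other than $\rho$ contains $w$ and a member of $\rho$ of nonzero level. The levels of such a facet generate $\cO$, so the facet lies in $D$. Hence $\rho$ is compressible.

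Otherwise, $\rho=\tau\cup\{v\}$, where $\tau$ consists of $n-2$ vectors of level $0$. Then $L$ is surjective on $\Span\{v,w\}$. By Lemma \ref{lem:ded}(2), we can identify this module with $\cO^2$ in a way that preserves levels. This embeds $\cB_2[A;I]$ in the link of $\tau$ in $X$, with $\{v,w\}$ as an edge. By Lemma \ref{lem:rank2}, this graph contains a path $v=v_0,v_1,\dots,v_l$ with $L(v_l)=1$. The levels of $v_i$ and $v_{i+1}$ generate $\cO$, so the facets of $\tau\cup\{v_i,v_{i+1}\}$ containing both vectors lie in $D$. Consequently $\tau\cup\{v_i\}$ is compressible if $\tau\cup\{v_{i+1}\}$ is. Since $\tau\cup\{v_l\}$ lies in $D$, we conclude that $\rho$ is compressible.
\end{proof}

\subsection{The Inductive Step}

In this subsection we fix $n\geq3$, and assume that Theorem \ref{thm:CM} holds in all ranks less than $n$. By Lemma \ref{lem:Y} and Proposition \ref{prop:join}, this has the following consequence.
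\begin{itemize}
\item[$(*)$] If $\sigma$ is a nonempty partial basis with $k=n-\abs\sigma\geq2$, and $A+N_\sigma$ is admissible, then $Y_\sigma[A]$ is $(k-2)$-connected.
\end{itemize}

\begin{lem}\label{lem:start}
The complex $\cB_n[A_0;0]$ is $(n-2)$-connected.
\end{lem}

\begin{proof}
Call this complex $X$, and let $X_0$ be the full subcomplex on the vertices of level $0$. We apply Lemma \ref{lem:bad}. Let $\sigma$ be a bad simplex, and put $k=n-\abs\sigma$. The members of $\sigma$ have level $1$, so $N_\sigma=\cO$, and any partial basis containing $\sigma$ can be completed by vectors of level $0$. Hence $G_\sigma=Y_\sigma[\{0\}]$. This complex is nonempty if $k=1$, and is $(k-2)$-connected by $(*)$ if $k\geq2$. For $k=0$ there is nothing to check. So $(X,X_0)$ is $(n-2)$-connected.

A simplex of $X_0$ lies in a basis with levels in $\{0,1\}$. Subtracting one vector of level $1$ from the others of level $1$, we see that the simplex lies in a basis of $\ker L$. Thus $X_0$ is contained in the star of $e_n$. The inclusion $X_0\to X$ is both null-homotopic and $(n-2)$-connected, so $X$ is $(n-2)$-connected.
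\end{proof}

\begin{lem}\label{lem:growA}
Let $H$ be an ideal, and let $A\supseteq A_H$. Suppose that $H+a\cO$ is tame for every $a\in A\setminus A_H$. If $\cB_n[A_H;H]$ is $(n-2)$-connected, then so is $\cB_n[A;H]$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:complete}(1), $X_0=\cB_n[A_H;H]$ is the full subcomplex of $X=\cB_n[A;H]$ on the vertices with level in $A_H$. Let $\sigma$ be a bad simplex, and put $k=n-\abs\sigma$. By Lemma \ref{lem:bad}, it suffices to show that $G_\sigma$ is $(k-2)$-connected.

The simplex $\sigma$ has no level in $1+H$, but it lies in a maximal simplex of $X$, which has one. So $k\geq1$ and $G_\sigma$ is nonempty. We may therefore assume that $k\geq2$. By hypothesis $H+N_\sigma$ is tame, so
\[A_H+N_\sigma=N_\sigma\cup(1+H+N_\sigma)\]
is admissible. By $(*)$, the complex $Y=Y_\sigma[A_H]$ is $(k-2)$-connected. We finish by showing that $G_\sigma$ is a retract of $Y$.

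Lemma \ref{lem:complete}(1) gives $G_\sigma\subseteq Y$. A maximal simplex of $Y$ lies in $G_\sigma$ as soon as one of its levels is in $1+H$. Let $\tau=\{x_1,\dots,x_k\}$ be any other maximal simplex. All of its levels are $0$, so $N_\sigma=\cO$, and $\Span\sigma$ contains a vector $z$ of level $1$. The join
\[\{x_1,x_1+z\}*\dots*\{x_k,x_k+z\}\]
of $k$ copies of $S^0$ is a $(k-1)$-sphere in $Y$. Its maximal simplices other than $\tau$ lie in $G_\sigma$, and they form a disk with boundary $\partial\tau$. Mapping each such $\tau$ onto its disk, relative to the boundary, defines a retraction $Y\to G_\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:CM}}

\begin{proof}[Proof of Theorem \ref{thm:CM}]
Write $A=J\cup(1+I)$, with $J\subseteq I$ and $I$ tame. The complex $\cB_n[A]$ contains the standard basis, and each of its simplices lies in one of dimension $n-1$. This settles $n=1$. Together with Lemma \ref{lem:rank2} and \eqref{eq:auto}, it also settles $n=2$.

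Let $n\geq3$, and assume the theorem in smaller ranks. The link of a simplex $\sigma$ is $Y_\sigma[A]$. It is nonempty if $\abs\sigma=n-1$, and has the required connectivity by $(*)$ if $\abs\sigma\leq n-2$. It remains to show that $\cB_n[A]$ is $(n-2)$-connected.

Let $\fq$ be the product of the distinct prime ideals dividing $m$, and set $H=I\cap\fq$. Then $H$ is tame. Every element of $1+H$ is prime to $m$, and so generates a tame ideal. Consider the inclusions
\[\cB_n[A_0;0]\ \subseteq\ \cB_n[A_H;0]\ \subseteq\ \cB_n[A_H;H]\ \subseteq\ \cB_n[A;H]\ \subseteq\ \cB_n[A;I].\]
We check in turn that the five complexes are $(n-2)$-connected.
\begin{itemize}
\item For the first, this is Lemma \ref{lem:start}.
\item For the second, apply Lemma \ref{lem:growA} to the zero ideal and the set $A_H$. Its hypothesis holds because the elements of $1+H$ generate tame ideals.
\item For the third, apply Lemma \ref{lem:growH} to the ideals $0\subseteq H$ and the set $A_H$.
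\item For the fourth, apply Lemma \ref{lem:growA} to the ideal $H$ and the set $A$. Its hypothesis holds because $H$ is tame.
\item For the fifth, apply Lemma \ref{lem:growH} to the ideals $H\subseteq I$ and the set $A$.
\end{itemize}
By \eqref{eq:auto}, the fifth complex is $\cB_n[A]$.
\end{proof}

\section{Generators for the Steinberg Module}

\subsection{Proof of Theorem \ref{thm:apts}}

We begin with a necessary condition for generation by apartments, valid over any commutative ring. For PIDs, compare \cite{MPWY}.

\begin{prop}\label{prop:necessary}
Let $R$ be commutative. If apartment classes generate $\St_n(R)$ for some $n\geq2$, then elementary matrices generate $\SL_2(R)$.
\end{prop}

\begin{proof}
Let $Q$ be the quotient of $\St_2(R)$ by its apartment classes. We first show that $Q=0$, for which we may assume that $n\geq3$. Fix a vertex $V$ of rank $2$. By Proposition \ref{prop:retract}, the map $q_V$ induces a surjection on top homology
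\[\St_n(R)\to\St_2(R)\otimes\St_{n-2}(R).\]
On cycles, this map keeps only the simplices containing $V$. So the apartment class of a basis goes to zero unless two members of the basis span $V$, in which case it goes to a tensor product of apartment classes, up to sign. Hence $Q\otimes\St_{n-2}(R)=0$. The group $\St_{n-2}(R)$ is nonzero and free abelian, so $Q=0$.

Form the graph on the vertices of $\cT_2(R)$ in which complementary summands are adjacent. Its reduced zeroth homology is $Q$, so it is connected. Let $E\subseteq\SL_2(R)$ be generated by the elementary matrices. The neighbors of $e_1R$ are the lines $(te_1+e_2)R$, and all of them lie in the $E$-orbit of $e_1R$. This orbit is thus closed under adjacency, so $E$ is transitive on vertices. The stabilizer of $e_1R$ in $\SL_2(R)$ consists of triangular matrices, which lie in $E$ by Whitehead's lemma. Therefore $E=\SL_2(R)$.
\end{proof}

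\begin{proof}[Proof of Theorem \ref{thm:apts}]
$(1)\Rightarrow(2)$: We follow \cite{CFP} and \cite[\S5.1]{Sca}. For $j<n$, coordinate projection retracts the link of $\{e_{j+1},\dots,e_n\}$ onto $\cB_j(\cO)$. So $\cB_j(\cO)$ is $(j-2)$-connected. As $\cO$ satisfies $SR_3$, Theorem \ref{thm:conn} now shows that the joins \eqref{eq:fiber} are $(n-3)$-connected. By Lemma \ref{lem:fiber}, the map
\[\Span_*\colon\tilde{\HH}_{n-2}(\cB'_n(\cO))\to\St_n(\cO)\]
is surjective. Since $\tilde{\HH}_{n-2}(\cB_n(\cO))=0$, the source is generated by the boundaries of bases. These map to apartment classes.

$(2)\Rightarrow(3)$: This is Proposition \ref{prop:necessary}.

$(3)\Rightarrow(4)$: Cohn \cite[Theorem 6.1]{Cohn} proved that (3) fails for the non-Euclidean imaginary quadratic rings of integers.

$(4)\Rightarrow(1)$: Write $\cO=\cO_S$. If $\abs S=1$, then $\cO$ is $\bbZ$ or an imaginary quadratic ring of integers. By (4) it is Euclidean, and (1) is Maazen's theorem \cite{Maazen}. If $\abs S\geq2$ and $S$ contains a non-complex place, then (1) is \cite[Theorem E]{CFP}. In the remaining case, $\cO$ is the ring of integers of a totally imaginary field of degree at least $4$, and (1) is Theorem \ref{thm:CM} with $A=\cO$.
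\end{proof}

\subsection{Proof of Theorem \ref{thm:appl}}

\begin{proof}[Proof of Theorem \ref{thm:appl}]
Let $h$ be the class number of $K$. By \cite[Theorem D]{CFP}, the group in (1) has dimension at least $(h-1)^{n-1}$, so it is nonzero if $h>1$. If $h=1$, then $\cT_n(\cO_K)\cong\cT_n(K)$, and Borel--Serre duality \cite{BS} gives
\[\HH^\nu(\SL_n(\cO_K);\bbQ)\cong\big(\St_n(\cO_K)\otimes\bbQ\big)_{\SL_n(\cO_K)}.\]
By Theorem \ref{thm:apts}, the right side is spanned by apartment classes. The class of a basis $v_1,\dots,v_n$ is negated by the element of $\SL_n(\cO_K)$ which sends $v_1$ to $v_2$, sends $v_2$ to $-v_1$, and fixes the other $v_i$. So the coinvariants vanish.

The main theorem of Bernard--Miller--Sroka \cite{BeMS} gives the conclusion of (2) for every ring with invariant basis number over which stably free modules are free and every $\cB_n$ is Cohen--Macaulay. The first two conditions hold for all Dedekind domains, and the third holds for $\cO_K$ by Theorem \ref{thm:apts}.
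\end{proof}

\end{document}
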